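\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ce}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\Smb}{\overline{Sm}}
\newcommand{\bA}{\overline{\mathcal A}}
\newcommand{\bX}{\overline X}
\newcommand{\chb}{\overline{ch}}
\newcommand{\Lot}{\otimes^{L}}

\begin{document}

\title[Character values and Hochschild homology in arbitrary rank]
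{Character values and Hochschild homology\\ in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for all reductive groups with compact center over a non-Archimedean local field, a conjecture of Bezrukavnikov and Kazhdan which they established for $SL(2)$. It recovers the character of an admissible representation at compact elements from weighted orbital integrals of its Chern character, taken in the Hochschild homology of the compactified category of smooth modules.

The main step is a second conjecture of theirs, known for $PGL(2)$: averaging identifies the coinvariants of the space of weightless functions with the space of invariant distributions of bounded support and bounded depth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $F$ is a non-Archimedean local field of any characteristic and $G$ is the group of $F$-points of a connected reductive group with compact center.

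The purpose of this article is to prove two conjectures of Bezrukavnikov and Kazhdan \cite{BK}. One of them (Conjecture 4.3 there) is a homological formula for character values at compact elements. The other (Conjecture 2.9) describes the space in which that formula takes place.

Two earlier formulas lie behind them. Let $\cH$ be the Hecke algebra of $G$ and $\rho$ a representation of finite length. At an elliptic element, the character $\chi_\rho$ is an orbital integral of the Chern character $ch(\rho)\in HH_0(\cH)$; this was conjectured by Kazhdan and proved in \cite{SS}, \cite{Bz}. If $\rho$ is cuspidal, then by Arthur \cite{Ar} the value of $\chi_\rho$ at any regular semisimple $g$ is the weighted orbital integral $WO_g$ of a matrix coefficient.

The functional $WO_g$ is not invariant, so it is not defined on $HH_0(\cH)$. It becomes invariant on the subspace $\KK\subset\cH$ of \emph{weightless} (or strongly cuspidal) functions. For $f\in\KK$ the average $\hat f$ of the conjugates of $f$ is a well defined invariant distribution, and its value at $g$ is $WO_g(f)$. Our first result, Theorem \ref{thmK}, says that $f\mapsto\hat f$ is an isomorphism
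\begin{equation}\label{intro1}
\KK_G\cong\cE,
\end{equation}
where $\cE$ consists of the invariant distributions whose support is bounded modulo conjugation and which live on finitely many Bernstein components.

To attach an element of $\KK_G$ to $\rho$, the paper \cite{BK} introduces a compactification $\Smb$ of the category $Sm$ of finitely generated smooth modules, and the compactly supported Hochschild homology $HH^c_*(Sm)$. The Chern character $\chb(\rho)\in HH_0(\Smb)$ comes from $HH_0^c(Sm)$. Let $\KK^c\subset\KK$ consist of the functions supported on compact elements. Our second result, Theorem \ref{thmHH}, gives a canonical isomorphism
\begin{equation}\label{intro2}
Im\bigl(HH_0^c(Sm)\to HH_0(\Smb)\bigr)\cong\KK^c_G
\end{equation}
under which the average of $\chb(\rho)$ is the restriction of $\chi_\rho$ to the compact elements. Thus for compact regular semisimple $g$
\begin{equation}\label{intro3}
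WO_g(\chb(\rho))=\chi_\rho(g).
\end{equation}

In \cite{BK}, \eqref{intro2} and \eqref{intro3} are proved for $SL(2)$, and \eqref{intro1} for $PGL(2)$ in characteristic zero. The analogue of \eqref{intro1} for one regular orbit is proved there when the centralizer has split rank at most one. We know of no later progress on either conjecture. In characteristic zero, the inclusion $\hat f\in\cE$ and results on the size of the image are due to Waldspurger \cite{W2} and Beuzart-Plessis \cite{BP}; the essential new point in \eqref{intro1} is injectivity. Character formulas of another kind, based on truncated averages of matrix coefficients, are given in \cite{KY}, \cite{AGKS}.

We exhaust $\cH$, with the conjugation action, by modules which are described by systems of finite rank projections indexed by the Bruhat--Tits building. Weightless functions become the compactly supported sections of the corresponding sheaf. The obstruction to \eqref{intro1} then lies in the higher cohomology with compact support. We control it by means of an explicit contracting homotopy, which is bounded in an $\ell^1$ norm weighted by a Busemann function. The isomorphism \eqref{intro2} is deduced from \eqref{intro1} with the help of Serre duality.

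Sheaves on the building defined by projections, and their acyclicity on convex subcomplexes, come from Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}. Contractions of buildings with norm estimates were used for other purposes in \cite{OS}, \cite{BS}, and displacement functions were applied to invariant distributions in \cite{BM}.

\section{Weightless functions and invariant distributions}\label{secK}

\subsection{The statement}
We fix Haar measures and regard elements of $\cH$ as functions. Set ${}^\gamma f(g)=f(\gamma^{-1}g\gamma)$ and $\langle f,h\rangle=\int f\bar h$. For a parabolic subgroup $P=LU$ put
$$f^P(l)=\int_Uf(lu)\,du,\qquad l\in L.$$
The space $\KK$ consists of those $f$ for which $f^P=0$ whenever $P\ne G$. For such $f$ the function $\gamma\mapsto\langle{}^\gamma f,h\rangle$ has compact support (see Lemma \ref{KM}). So
$$\hat f(h)=\int_G\langle{}^\gamma f,\bar h\rangle\,d\gamma$$
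belongs to the space $\cD^G$ of invariant distributions, and $f\mapsto\hat f$ defines a map $\tau:\KK_G\to\cD^G$.

Write $G(C)$ for the union of the conjugates of a set $C$. Let $\cE\subset\cD^G$ consist of the distributions $\alpha$ such that $supp(\alpha)\subset G(C)$ for a compact set $C$, and $\alpha=z*\alpha$ for a finite sum $z$ of primitive idempotents of the Bernstein center. Let $G^c$ be the set of compact elements; it is open and closed.

\begin{theorem}\label{thmK}
a) The map $\tau$ is an isomorphism $\KK_G\cong\cE$.

b) It identifies $\KK^c_G$ with the span of the distributions $1_{G^c}\chi_\rho$, where $\rho$ runs over the irreducible representations.
\end{theorem}

\begin{remark}
In \cite{BK} the space $\cE$ is first defined by conditions on germs. For $char(F)=0$ that definition is equivalent to ours by \cite[Remark 2.4]{BK}. So in this case we obtain all of \cite[Conjecture 2.9]{BK}, including its part (c) on single regular orbits (see \cite[Remark 2.11]{BK}). In positive characteristic we make no claim about germs.
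\end{remark}

Let $R(G)$ be the complexified Grothendieck group of representations of finite length, and let $i_P$ denote normalized induction. Besides the theory of the Bernstein center \cite{Be}, we use the following results. They hold in any characteristic and for any center.

\begin{itemize}
\item \emph{Density} (\cite{Ka}, \cite{HL}). If $\chi_\rho(h)=0$ for all irreducible $\rho$, then $h$ vanishes in the cocenter $\cH_G=\cH/[\cH,\cH]$.
\item \emph{Trace Paley--Wiener theorem} (\cite{BDK}, \cite{HL}). Suppose that a linear form on $R(G)$ vanishes on almost all Bernstein components and is a regular function of the unramified character $\psi$ on every family $i_P(\pi\otimes\psi)$. Then it equals $\rho\mapsto\chi_\rho(h)$ for some $h\in\cH$.
\item \emph{Howe's finiteness} (\cite{Cl}, \cite{BM}, \cite{He}). For a compact set $C$ and a compact open subgroup $K$, the invariant distributions supported in $G(C)$ have a finite dimensional space of restrictions to the bi-invariant subalgebra $\cH_K$.
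\end{itemize}

We first prove a version of the Theorem for an abstract class of modules, and return to $\cH$ in \S\ref{secproj}.

\subsection{Systems of projections}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_k$, where $\Gamma_i$ is the group of $F$-points of a simply connected, isotropic, almost $F$-simple group. Let $\fB=\prod\fB_i$ be its building. A closed alcove $\fc_i\subset\fB_i$ is a strict fundamental domain for $\Gamma_i$. By a \emph{triangulation} of $\fB_i$ we mean the invariant one obtained from a linear triangulation of $\fc_i$. We order the vertices in $\fc_i$; this orders the vertices of every simplex invariantly. The notation $a\ll b$ means $a\le const\cdot b$.

\begin{definition}\label{defsys}
A \emph{geodesic system} is a smooth $\Gamma$-module $M$ with an invariant inner product and self-adjoint idempotents $\ep^i_x$, $x\in\fB_i$, subject to the following conditions.
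\begin{enumerate}
\item We have $\gamma\ep^i_x\gamma^{-1}=\ep^i_{\gamma x}$ for $\gamma\in\Gamma$, and $\ep^i_x$ commutes with $\ep^j_y$ for $i\ne j$. For $x=(x_i)\in\fB$ the image $M_x$ of $\ep_x=\prod\ep^i_{x_i}$ is finite dimensional, and these images span $M$.
\item For some triangulation, $\ep^i_x=\ep^i_\sigma$ depends only on the open simplex $\sigma$ containing $x$, and $\ep^i_\theta\le\ep^i_\sigma$ if $\sigma$ is a face of $\theta$.
\item We have $\ep^i_x\ep^i_z\ep^i_y=\ep^i_x\ep^i_y$ if $z$ lies on the segment $[x,y]$.
\item For $v,w\in M$ and a compact open subgroup $K\subset\Gamma_i$,
$$|\langle\gamma v,w\rangle|\ll|K\gamma K/K|^{-1},\qquad\gamma\in\Gamma_i.$$
\end{enumerate}
\end{definition}

Conditions (1)--(3) are a variant of the consistency axioms of \cite{MS}. Condition (2) survives refinement of the triangulation, and (4) does not depend on the choice of $K$.

Let $\KK(M)$ be the space of $v\in M$ such that $\gamma\mapsto\langle\gamma v,w\rangle$ has compact support for every $w\in M$. By (1) and (2), this is equivalent to the vanishing of $\ep_xv$ for $x$ outside a bounded set. Let $M^\dagger$ be the space of conjugate-linear functionals on $M$. Its invariant part is finite dimensional.

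\begin{prop}\label{abstract}
For a geodesic system $M$, the map sending $v$ to the functional $w\mapsto\int_\Gamma\langle\gamma v,w\rangle d\gamma$ is an isomorphism $\KK(M)_\Gamma\to(M^\dagger)^\Gamma$.
\end{prop}

In \S\S\ref{sechom}--\ref{secsimple} we prove this for $k=1$, and we omit the index $i$.

\subsection{A contracting homotopy}\label{sechom}
For a subcomplex $\Sigma\subset\fB$ let $C^q(\Sigma)=\prod M_\sigma$, where the product is over the $q$-simplices of $\Sigma$. The differential is $dc(\theta)=\sum_j(-1)^j\ep_\theta c(\partial_j\theta)$. Let $C_c^\bullet(\Sigma)$ be the subcomplex of finitely supported cochains. For $c\in C^0_c(\Sigma)$ put
$$m(c)=\sum_{\eta\subset\Sigma}(-1)^{\dim\eta}\,\ep_\eta\,c(\text{last vertex of }\eta)\in M.$$

\begin{lem}\label{homotopy}
If $\Sigma$ is convex, there are maps $s:C_c^{q+1}(\Sigma)\to C^q(\Sigma)$ such that:

a) the matrix entry $M_\sigma\to M_\theta$ of $s$ has norm $\ll\|\ep_\theta\ep_\sigma\|$;

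b) $ds+sd=Id$ in positive degrees, and $(c-sdc)(x)=\ep_xm(c)$ for $c\in C^0_c(\Sigma)$.
\end{lem}

\begin{proof}
Two simplices $\eta$, $\theta$ of dimensions $p$, $q$ lie in a common apartment. Let $[\eta,\theta]$ be the affine singular $(p+q+1)$-simplex whose vertices are those of $\eta$ followed by those of $\theta$. It does not depend on the apartment. Let $W_\zeta$ be the Whitney form of a simplex $\zeta$, and define a simplicial chain
$$J(\eta,\theta)=\sum_\zeta J(\eta,\theta)_\zeta\cdot\zeta,\qquad J(\eta,\theta)_\zeta=\int_{[\eta,\theta]}W_\zeta .$$
Stokes' formula gives
$$\partial J(\eta,\theta)=J(\partial\eta,\theta)-(-1)^pJ(\eta,\partial\theta).$$
Here the boundary of a vertex is $\emptyset$, and $J(\emptyset,\theta)=\theta$, $J(\eta,\emptyset)=\eta$. The coefficients $J(\eta,\theta)_\zeta$ are uniformly bounded. Indeed, $[\eta,\theta]$ is either degenerate or embedded in an apartment, and $W_\zeta$ is a bounded form supported in the star of $\zeta$. If $J(\eta,\theta)_\zeta\neq0$, then $\zeta$ is a face of an open simplex $\zeta'$ which meets a segment from a point of $\bar\eta$ to a point of $\bar\theta$. In particular $J(\eta,\theta)$ is a chain in $\Sigma$ if $\eta,\theta\subset\Sigma$.

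We claim that
\begin{equation}\label{absorb}
\ep_\theta\ep_\zeta=\ep_\theta\ep_\eta\quad\text{if $\eta$ is a face of $\zeta$ and }J(\eta,\theta)_\zeta\ne0.
\end{equation}
By (2) and (3) we have $\ep_\theta\ep_{\zeta'}\ep_\eta=\ep_\theta\ep_\eta$. Since $\ep_{\zeta'}\le\ep_\zeta\le\ep_\eta$, this reads $\ep_\theta\ep_{\zeta'}=\ep_\theta\ep_\eta$. Multiplying on the right by $\ep_\zeta$ we get $\ep_\theta\ep_{\zeta'}=\ep_\theta\ep_\zeta$, which proves \eqref{absorb}.

Let $\eta^*$ be the scalar cochain dual to $\eta$. The cup product $\eta^*\cup c$ takes the value $\ep_\zeta c(\sigma)$ on a simplex $\zeta$ with front face $\eta$ and complementary back face $\sigma$, and is zero on other simplices. The usual Leibniz rule holds. For a cochain $\phi$ and a chain $J$ put $(\phi,J)=\sum J_\zeta\phi(\zeta)\in M$. If $\phi$ is supported on simplices having $\eta$ as a face, then \eqref{absorb} implies
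\begin{equation}\label{stokes}
\ep_\theta(d\phi,J(\eta,\theta))=\ep_\theta(\phi,\partial J(\eta,\theta)).
\end{equation}
Define
$$sc(\theta)=\sum_{\eta\subset\Sigma}(-1)^{\dim\eta}\,\ep_\theta(\eta^*\cup c,\,J(\eta,\theta)).$$
A matrix entry of $s$ is a combination, with bounded coefficients, of boundedly many operators $\ep_\theta\ep_\zeta=\ep_\theta\ep_\sigma\ep_\zeta$, where $\sigma$ is a face of $\zeta$. This gives (a).

Now let $c$ and $\theta$ both have degree $q$. Apply \eqref{stokes} to $\phi=\eta^*\cup c$ and sum over $\eta$:
\begin{multline*}
\sum_\eta\ep_\theta(d\eta^*\cup c,J(\eta,\theta))+sdc(\theta)\\
=\sum_\eta\ep_\theta(\eta^*\cup c,J(\partial\eta,\theta))
-\sum_\eta(-1)^{\dim\eta}\ep_\theta(\eta^*\cup c,J(\eta,\partial\theta)).
\end{multline*}
The first sum on the left cancels the terms with $\dim\eta>0$ in the first sum on the right. The remaining terms of the latter add up to $c(\theta)$. The last sum is $dsc(\theta)$ if $q>0$, and $\ep_\theta m(c)$ if $q=0$. This gives (b).
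\end{proof}

Write $C^\bullet=C^\bullet(\fB)$ and $C_c^\bullet=C_c^\bullet(\fB)$.

\begin{cor}\label{H0}
We have $H^0(C_c^\bullet)=\KK(M)$ and $H^0(C^\bullet)=M^\dagger$.
\end{cor}

\begin{proof}
By the Lemma, a finitely supported $0$-cocycle on a convex $\Sigma$ has the form $x\mapsto\ep_xv$ with $v\in\sum_{x\in\Sigma}M_x$. This $v$ is unique, because the projections are orthogonal. Taking $\Sigma=\fB$ we get the first assertion.

A functional $\lambda\in M^\dagger$ defines a cocycle $c$ by $\langle c(x),w\rangle=\lambda(w)$, $w\in M_x$, and $c$ determines $\lambda$. Every cocycle arises in this way, since $\fB$ is exhausted by finite convex subcomplexes, for instance the fixed sets of small compact open subgroups.
\end{proof}

\subsection{Almost simple groups}\label{secsimple}
Let $Q=LU$ be a proper parabolic subgroup of $\Gamma$, and let $\delta_Q(g)=|\det Ad(g)|_{Lie\,U}|$. Choose a minimal parabolic $B\subset Q$ and an apartment $\fa$ adapted to $B$ and $L$. Take as the origin of $\fa$ a special vertex $o$, with stabilizer $K$. Let $r:\fB\to\fa$ be the retraction which is invariant under the unipotent radical of $B$.

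Let $\varrho$, $\varrho_Q$, $\varrho_L=\varrho-\varrho_Q$ be the half-sums of the roots, counted with multiplicities, in $B$, $U$, $B\cap L$. We regard them as linear functions on $\fa$, normalized by $e^{2\varrho(ao)}=\delta_B(a)$ for $a$ in the split torus. Set
$$\omega(x)=e^{2\varrho_Q(r(x))}.$$
The function $-\log\omega$ is a positive multiple of the Busemann function of a point at infinity fixed by $Q$. So it is convex and Lipschitz, and $\omega(gx)=\delta_Q(g)\omega(x)$ for $g\in Q$. The horoballs $\Sigma_t=\{\omega\ge t\}$, $t\in\delta_Q(Q)$, are convex. Since $Q$ has finitely many orbits on alcoves and $\delta_Q(Q)$ is discrete, we can refine the triangulation so that all $\Sigma_t$, for the finitely many standard $Q$, are subcomplexes. For a simplex $\sigma$ let $\omega(\sigma)$ be the value at its barycenter.

\begin{lem}\label{schur}
We have $\sum_\theta\|\ep_\theta\ep_\sigma\|\,\omega(\theta)^{1/2}\ll\omega(\sigma)^{1/2}$, uniformly in $\sigma$.
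\end{lem}

\begin{proof}
Both sides transform in the same way under $Q$, which has finitely many orbits on simplices. So we may fix $\sigma$. By (4) and finiteness of ranks, $\|\ep_{\gamma\theta}\ep_\sigma\|\ll|K\gamma K/K|^{-1}$ for $\theta\subset\fc$. It is therefore enough to prove convergence of
$$\sum_{\gamma\in\Gamma/K}|K\gamma K/K|^{-1}\omega(\gamma o)^{1/2}
=\sum_\lambda\int_Ke^{\varrho_Q(r(k\lambda))}dk.$$
Here $vol(K)=1$, and $\lambda$ runs over the dominant points of the lattice $\Gamma o\cap\fa$.

The point $r(k\lambda)$ lies in the convex hull of the Weyl group orbit $W\lambda$ \cite[4.4.4]{BT}. The integral $\int_Ke^{\varrho(r(k\lambda))}dk$ is the Harish-Chandra function, which is $\ll(1+|\lambda|)^Ne^{-\varrho(\lambda)}$ for some $N$ \cite[Lemme II.1.1]{W1}. Hence the term of index $\lambda$ is
$$\ll(1+|\lambda|)^N\max_{w\in W}e^{-\varrho_L(w\lambda)-\varrho(\lambda)}.$$
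Summing over roots with multiplicities, we have
$$-\varrho_L(w\lambda)\le\frac12\sum_{\alpha\text{ in }B\cap L}|\alpha(w\lambda)|
=\varrho(\lambda)-\frac12\sum_{\alpha\text{ in }U}|\alpha(w\lambda)|.$$
The root system is irreducible and $Q\ne\Gamma$, so the roots in $U$ span $\fa^*$. Thus the terms decay exponentially in $|\lambda|$.
\end{proof}

The next statement is the key step.

\begin{lem}\label{key}
The complex $(C_c^\bullet\otimes\delta_Q^{-1})_Q$ has no cohomology in positive degrees.
\end{lem}

\begin{proof}
For a convex subcomplex $\Sigma$ let $\ell^\bullet(\Sigma)$ be the complex of cochains with
$$\sum_\sigma\|c(\sigma)\|\,\omega(\sigma)^{1/2}<\infty.$$
By Lemmas \ref{homotopy}(a) and \ref{schur}, $s$ extends to a bounded operator on $\ell^\bullet(\Sigma)$. Likewise $c\mapsto(\ep_xm(c))_{x\in\fB}$ extends to a bounded operator from $\ell^0(\Sigma)$ to the cocycles in $\ell^0(\fB)$. The identities of Lemma \ref{homotopy}(b) persist by continuity. So $\ell^\bullet(\Sigma)$ is exact in positive degrees, and every cocycle in $\ell^0(\Sigma)$ extends to a cocycle in $\ell^0(\fB)$. By the long exact sequence, the kernel of the surjection $\ell^\bullet(\fB)\to\ell^\bullet(\Sigma)$ is exact in positive degrees.

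Let $\cL^\bullet\subset\ell^\bullet(\fB)$ consist of the cochains which vanish on some $\Sigma_t$ and are fixed by an open subgroup of $Q$. This is a complex of smooth $Q$-modules containing $C_c^\bullet$. It is exact in positive degrees, since a primitive can be averaged over a compact subgroup of $Q$.

The function $\omega$ is bounded on the support of any $c\in\cL^\bullet$. Hence $\sum\|c(\sigma)\|\omega(\sigma)<\infty$. The left Haar measure of the stabilizer $Q_\sigma$ is $\ll\omega(\sigma)$. It follows that the integral
$$Av(c)=\int_Qg\cdot c\ d_lg$$
converges absolutely on each simplex. It satisfies $Av(gc)=\delta_Q(g)Av(c)$, so it defines a map of complexes $(\cL^\bullet\otimes\delta_Q^{-1})_Q\to(C^\bullet)^Q$.

Each $C_c^q$ is a finite sum of modules compactly induced from compact open subgroups of $Q$. So it is projective, and $Av$ induces an isomorphism $(C_c^\bullet\otimes\delta_Q^{-1})_Q\to(C^\bullet)^Q$. In the derived category this isomorphism factors through the derived coinvariants of $\cL^\bullet\otimes\delta_Q^{-1}$. These have no cohomology in positive degrees.
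\end{proof}

\begin{lem}\label{nakayama}
Let $E$ be a finitely generated smooth $\Gamma$-module such that $H_0(Q,E\otimes\delta_Q^{-1})=0$ for all proper parabolic subgroups $Q$. Then $H_p(Q,E\otimes\delta_Q^{-1})=0$ for all such $Q$ and all $p$, and $H_p(\Gamma,E)=0$ for $p>0$.
\end{lem}

\begin{proof}
Let $I_Q$ be the smooth dual of $C^\infty(\Gamma/Q)$. Then $H_p(Q,E\otimes\delta_Q^{-1})^*=Ext^p_\Gamma(E,I_Q)$. The conclusions hold for the trivial module: the center of $L$ acts nontrivially on $\delta_Q$, and $\fB/\Gamma$ is contractible. So it suffices to show that $E'=Ker(E\to E_\Gamma)$ has no $Ext$ groups with $\Ce$ and with the $I_Q$. The module $E'$ is finitely generated, and the long exact sequences give $Hom(E',\Ce)=Hom(E',I_Q)=0$.

Let $\fm$ be the annihilator of $\Ce$ in the Bernstein center. It also annihilates the $I_Q$. The irreducible modules killed by $\fm$ are the constituents of $C^\infty(\Gamma/B)$, and this set is stable under duality. By Casselman's theorem \cite[X.4.11]{BW}, each of them is a quotient of some $C^\infty(\Gamma/Q)$, with $Q$ proper unless the module is trivial. Dually, each nontrivial one embeds in some $I_Q$ with $Q$ proper.

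Thus $E'/\fm E'$ has no irreducible quotient, so it is zero. By Nakayama's lemma $E'$ is killed by an element of $1+\fm$. That element acts by the identity on $\Ce$ and $I_Q$, so the $Ext$ groups vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abstract} for $k=1$]
The modules $E^q=H^q(C_c^\bullet)$ are finitely generated. We show by descending induction that $E^q$ satisfies the hypothesis of Lemma \ref{nakayama} for $q>0$. Suppose this is known for $E^j$, $j>q$. In the spectral sequence
$$H_p(Q,E^j\otimes\delta_Q^{-1})\Rightarrow H^{j-p}\bigl((C_c^\bullet\otimes\delta_Q^{-1})_Q\bigr)$$
the rows $j>q$ vanish. Hence $H_0(Q,E^q\otimes\delta_Q^{-1})$ equals the abutment in degree $q$, which is zero by Lemma \ref{key}.

Consequently $H_p(\Gamma,E^j)=0$ for $p,j>0$. The analogous spectral sequence for $\Gamma$ now gives $(E^0)_\Gamma\cong H^0((C_c^\bullet)_\Gamma)$. Averaging identifies $(C_c^\bullet)_\Gamma$ with $(C^\bullet)^\Gamma$. It remains to apply Corollary \ref{H0}.
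\end{proof}

\subsection{Products}
We finish the proof of Proposition \ref{abstract} by induction on $k$. Let $M^1\subset M$ be a subspace stable under $\Gamma$ and the projections. The orthogonal complement of $\ep_xM^1$ in $M_x$ is orthogonal to all of $M^1$. Hence $M=M^1\oplus(M^1)^\perp$, and both summands are geodesic systems. Finitely many of the spaces $M_x$ generate $M$, so $M$ is a finite orthogonal sum of simple systems. We may assume that $M$ is simple.

Choose $x_2,\dots,x_k$ such that $\ep^2_{x_2}\cdots\ep^k_{x_k}M\ne0$. This space is a geodesic system for $\Gamma_1$; let $M_1$ be a simple summand of it. Schur's lemma holds for $M_1$ because the projections have finite rank. In particular, an invariant sesquilinear form on $M_1$ for which the projections are self-adjoint is a multiple of the inner product.

The operators coming from the other factors commute with those coming from $\Gamma_1$, and the images of $M_1$ under them span $M$. Therefore $M=M_1\otimes M'$, compatibly with inner products. Embedding $M'$ in $M$ as $v\otimes M'$, with $0\ne v\in\ep^1_xM_1$, we see that $M'$ is a geodesic system for $\Gamma_2\times\dots\times\Gamma_k$. Pairing with pure tensors shows that $\KK(M)=\KK(M_1)\otimes\KK(M')$. The averaging map for $M$ is the tensor product of those for $M_1$ and $M'$, so it is an isomorphism. \qed

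\subsection{Projections in the Hecke algebra}\label{secproj}
Now let $\Gamma_i$ be the isotropic almost simple factors of the simply connected cover of the derived group of $G$. Then $\fB$ is the building of $G$. The map $\Gamma\to G$ has finite kernel, and its image $N$ is a closed normal cocompact subgroup. Let $N_i$ be the image of $\Gamma_i$. Fix integers $e,n\ge0$.

Let $K_x=U_x^{(e)}$ be the compact open subgroups of \cite[I.2]{SS}. They fix $x$, satisfy $gK_xg^{-1}=K_{gx}$, and shrink to the identity as $e\to\infty$. They depend only on the facet of $x$, and $K_y\subset K_x$ if $y$ lies in the closure of that facet. Suppose that $x$ lies in the apartment of a minimal Levi subgroup $Z$. Then for any choice of positive roots $K_x=K_x^-Z_eK_x^+$. Here $Z_e\subset Z$ does not depend on $x$, and $K_x^\pm$ is a product of root subgroups $K_x\cap U_\alpha$, each of which depends only on $\alpha(x)$ and grows with it.

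It follows that $K^i_{x_i}=K_x\cap N_i$ depends only on $x_i$, and that $K_x=Z_e\prod K^i_{x_i}$. Choosing the positive roots to be nonnegative on $y-x$, we also get
\begin{equation}\label{Kconv}
K^i_z=(K^i_z\cap K^i_x)(K^i_z\cap K^i_y)\qquad\text{for }z\in[x,y]\subset\fB_i.
\end{equation}

Choose a faithful representation of the adjoint group of $\Gamma_i$; the group $G$ acts on it. By \cite[Theorem 2.2.1]{La} there is an equivariant embedding of $\fB_i$ into the building of norms on this representation, which maps each apartment affinely into an apartment. Let $\nu_x(g)$ be the logarithm of the operator norm of $g$ with respect to the norm attached to $x\in\fB_i$. On every apartment $x\mapsto\nu_x(g)$ is a maximum of finitely many affine functions, so it is convex. It does not change if $g$ is multiplied by an element fixing $x$. For $x\in\fB$ put $\nu_x=\max_i\nu_{x_i}$. The set $\{g\mid\nu_x(g)\le n\}$ is compact and open, and for $n=0$ it is the stabilizer $G_x$.

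For $x\in\fB_i$ define two commuting projections on $\cH$. The first, $p_x$, is multiplication by the characteristic function of $\{\nu_x\le n\}$. The second, $a_x$, is averaging over right translations by $K^i_x$. Put $\ep^i_x=p_xa_x$. For $x\in\fB$ let $M_x\subset\cH$ be the space of right $K_x$-invariant functions supported on $\{\nu_x\le n\}$, and let
$$M=M(n,e)=\sum_{x\in\fB}M_x .$$
These spaces are stable under conjugation by $G$ and under complex conjugation. They increase with $n$ and $e$, and their union is $\cH$.

\begin{lem}
The space $M$, with the conjugation action of $\Gamma$ and the projections $\ep^i_x$, is a geodesic system.
\end{lem}

\begin{proof}
(1) Equivariance and commutativity are clear. Let $v\in M_y$, and let $y'$ be obtained from $y$ by replacing $y_i$ by $x\in\fB_i$. Take an apartment containing $y$ and $y'$. Its group $Z_e$ fixes it pointwise, so right translations by $Z_e$ commute with $\ep^i_x$. Hence $\ep^i_xv\in M_{y'}$. Thus $M$ is stable under the projections, and $\ep_xM=M_x$ for all $x\in\fB$.

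(2) Consider the polytopes $\{x\in\fc_i\mid\nu_x(g)\le n\}$. Such a polytope is empty unless the image of $g$ in the adjoint group lies in a fixed compact set, and it is a locally constant function of that image. So there are finitely many of them. Any triangulation in which they are subcomplexes satisfies (2).

(3) By \eqref{Kconv} we have $a_z=a'a''$, where $a'$ and $a''$ average over $K^i_z\cap K^i_x$ and $K^i_z\cap K^i_y$. Both commute with $p_z$, and $\ep^i_xa'=\ep^i_x$, $a''\ep^i_y=\ep^i_y$. Convexity of $\nu$ gives $p_xp_zp_y=p_xp_y$. Therefore
$$\ep^i_x\ep^i_z\ep^i_y=\ep^i_xp_z\ep^i_y=a_xp_xp_zp_ya_y=\ep^i_x\ep^i_y.$$

(4) We may take for $v$, $w$ the characteristic functions of left cosets of a compact open subgroup $K\subset G$. Then ${}^\gamma v$ is the characteristic function of a left coset of $\gamma K\gamma^{-1}$. So
$$\langle{}^\gamma v,w\rangle\le vol(K\cap\gamma K\gamma^{-1})=vol(K)\,|K\gamma K/K|^{-1}.$$
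The number $|K\gamma K/K|$ does not increase when $K$ is replaced by its preimage in $\Gamma_i$.
\end{proof}

Part (a) of the next lemma is due to Waldspurger (see \cite[Proposition 2.7]{BK}). We include an argument which works in any characteristic.

\begin{lem}\label{KM}
a) For $f\in\KK$ and $h\in\cH$ the function $\gamma\mapsto\langle{}^\gamma f,h\rangle$ on $G$ has compact support.

b) We have $\KK(M)=\KK\cap M$. In particular the property in (a) characterizes $\KK$.
\end{lem}

\begin{proof}
a) By the Cartan decomposition it suffices to consider $\gamma=a$ in a maximal split torus, with $|\beta(a)|\le1$ for all simple roots $\beta$ and $|\alpha(a)|$ very small for one of them. Let $P=LU$ be the maximal parabolic attached to $\alpha$, and $\bar U$ the opposite radical. We have $\langle{}^af,h\rangle=\int f(g)\bar h(aga^{-1})dg$.

Let $v$ span the line $\det(Lie\,U)$ in the exterior algebra of $Lie\,G$, and let $\chi$ be its weight. The span of $Gv$ is the sum of this line and of weight spaces whose weights are $\chi$ minus nonempty sums of roots in $U$. If $g$ contributes to the integral, then $g$ and $aga^{-1}$ lie in fixed compact sets, so $\|agv\|\ll|\chi(a)|$. Hence the components of $gv$ off the line are $\ll|\alpha(a)|$. This means that $gP$ is close to $P$ in $G/P$.

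We may therefore integrate over $g=\bar ulu$, with $\bar u$ in a small subgroup of $\bar U$ under which $f$ is left invariant. If $f(lu)\ne0$, then $u$ lies in a fixed compact set, so $aua^{-1}$ is close to $1$. The integrand is thus $f(lu)\bar h(a\bar ula^{-1})\delta_P(l)$. Its integral over $u$ vanishes.

b) One inclusion follows from (a). Conversely, let $f\in\KK(M)$ and let $P=LU$ be proper. Let $\fB_L\subset\fB$ be the union of the apartments of $L$, so that $U\fB_L=\fB$. For $z\in\fB_L$ let $M^L_z$ be the space of right $(K_z\cap L)$-invariant functions on $L$ supported on $\{\nu_z\le n\}$. Fix an element $a$ of the split center of $L$ which strictly expands $U$.

We have $\nu_{a^jz}(lu)=\nu_z(la^{-j}ua^j)=\nu_z(l)$ for large $j$. A bounded convex function on a ray is nonincreasing, so $\nu_z(l)\le\nu_z(lu)$. Hence $\phi\mapsto\phi^P$ maps $M_z$ to $M_z^L$. This map is invariant under conjugation by $U$, so $f^P\in\sum_zM_z^L$.

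On the other hand, let $l\in L$ satisfy $\nu_z(l)\le n$. For large $j$ we have $\ep_{a^jz}f=0$, so the integral of $f$ over $lK_{a^jz}$ is zero. Now
$$K_{a^jz}=(K_z\cap L)\cdot a^j(K_z\cap U)a^{-j}\cdot a^j(K_z\cap\bar U)a^{-j}.$$
As $j$ grows, the middle factor exhausts $U$ and the last one shrinks to $1$. So for large $j$ this integral is a positive multiple of $\int_{K_z\cap L}f^P(lk)dk$. Thus $f^P$ is orthogonal to every $M_z^L$, and $f^P=0$.
\end{proof}

\begin{cor}\label{finite}
The map $f\mapsto\hat f|_M$ is an isomorphism of finite dimensional spaces $(\KK\cap M)_G\to(M^*)^G$.
\end{cor}

\begin{proof}
Proposition \ref{abstract} and Lemma \ref{KM} give an isomorphism $(\KK\cap M)_N\to(M^*)^N$, defined by averaging over $N$. It commutes with the compact group $G/N$. Take coinvariants of this group on the left and invariants on the right.
\end{proof}

\subsection{Proof of Theorem \ref{thmK}}
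a) Every $f\in\KK$ lies in some $M(n,e)$. If $\hat f=0$, then by Corollary \ref{finite} the class of $f$ in $(\KK\cap M)_G$ is zero. So $\tau$ is injective. Similarly, if $h\in M$ is killed by all $\hat f$, then $h$ vanishes in $M_G$, hence in $\cH_G$. So $\tau(\KK_G)$ is weakly dense in $\cD^G$.

Convolution with an element of the Bernstein center, and multiplication by an invariant locally constant function, commute with conjugation and have adjoints on $\cH$. By Lemma \ref{KM} these operators preserve $\KK$, and they commute with $f\mapsto\hat f$. Since $f=z*f$ for a finite sum $z$ of primitive idempotents, we get $\hat f\in\cE$.

Conversely let $\alpha=z*\alpha\in\cE$. The translation length of an element of $G$ on $\fB$ is a locally constant invariant function. Let $\Omega$ be the set where it is at most $t$. This set is open and closed, it lies in $G(C)$ for some compact $C$, and for large $t$ it contains $supp(\alpha)$. Consider the weakly continuous operator
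$$S:\cD^G\to\cD^G,\qquad S\beta=z*(1_\Omega\beta).$$
For small $K$ the distribution $S\beta$ is determined by the restriction of $1_\Omega\beta$ to $\cH_K$. So $S$ has finite rank by Howe's finiteness. By weak density, $S\tau(\KK_G)=S\cD^G$. The right hand side contains $\alpha=S\alpha$, and the left hand side lies in $\tau(\KK_G)$.

b) Let $M=M(0,e)$, so that $M_x$ is the space of functions on $G_x/K_x$. The space $\KK^c$ is the union of the $\KK\cap M(0,e)$. Let $Irr_e$ be the set of irreducible representations having a nonzero $K_x$-fixed vector for some $x$. Let $\cE_e$ be the span of the $1_{G^c}\chi_\rho$, $\rho\in Irr_e$. It suffices to prove that $\cE_e=\{\hat f\mid f\in\KK\cap M\}$.

We use two results of Meyer and Solleveld \cite{MS}. First, the modules generated by their $K_x$-fixed vectors form a Serre subcategory. Hence $Irr_e$ is a union of Bernstein components \cite[\S3]{BuK}. Second, let $\rho\in Irr_e$ and let $h$ be supported in a compact subgroup. Then for any sufficiently large finite convex set of facets $\Sigma$ invariant under that subgroup,
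$$\chi_\rho(h)=\sum_{\sigma\in\Sigma}(-1)^{\dim\sigma}\int_{G_\sigma}h(g)\,or_\sigma(g)\,Tr(g,\rho^{K_\sigma})\,dg,$$
where $G_\sigma$ is the stabilizer of the facet $\sigma$ and $or_\sigma$ is its orientation character. The right hand side is the value of $\chi_\rho$ on an element of $M$ which depends only on $h$ and $\Sigma$. So the restriction map $\cE_e\to(M^*)^G$ is injective, and $\cE_e$ is finite dimensional.

Let $f\in\KK\cap M$, and suppose that $h\in\cH$ is killed by $\cE_e$. By the density theorem, $1_{G^c}h$ is congruent modulo commutators to a function $h'$ belonging to the Bernstein components outside $Irr_e$. The right average of $h'$ over each $K_x$ is zero, so $h'$ is orthogonal to $M$. Hence $\hat f(h)=\hat f(1_{G^c}h)=\hat f(h')=0$. This shows that $\hat f\in\cE_e$. By Corollary \ref{finite} these distributions $\hat f$ restrict onto $(M^*)^G$. So they fill $\cE_e$. \qed

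\section{Admissible modules in the compactified category}\label{seccomp}

\subsection{The compactified category}
We need the following properties of $\Smb$ from \cite[\S3]{BK}.

The category $\Smb$ is a direct sum over the components $X=Spec(Z)$ of the spectrum of the Bernstein center. The summand for $X$ is the category of coherent modules over a coherent sheaf of algebras $\bA$ on a projective variety $\bX\supset X$. The algebra $A=\Gamma(X,\bA)$ is a direct factor of some $\cH_K$, and its modules form the Bernstein block of $X$.

The variety $\bX$ is a finite quotient of the toric variety defined by the fan of root hyperplanes. Its strata are indexed by conjugacy classes of parabolic subgroups $P=LU$, and a one-parameter subgroup along the ray of a maximal parabolic $P$ has its limit in the stratum of $P$. Near that stratum, $\bA$ is \'etale locally Morita equivalent to a block of the Hecke algebra of a submonoid $L^+\subset L$. For maximal $P$ one has $L^+=L^0\rtimes\mathbb Z_{\ge0}$, where $L^0$ is generated by the compact subgroups of $L$.

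The algebra $A$ has finite homological dimension. So a representation of finite length defines a perfect complex of $\bA$-modules with finite support. The Hecke algebra of $L^0\rtimes\mathbb Z_{\ge0}$ is a skew polynomial ring over that of $L^0$. Hence $\bA$ also has finite homological dimension along the strata of maximal parabolics. We assume nothing of this kind about the deeper strata.

\subsection{Unramified twists}
Let $R'(G)\subset R(G)$ be spanned by the differences $i_P(\pi\otimes\psi)-i_P(\pi)$, where $P=LU$ is any parabolic, $\pi$ is an irreducible representation of $L$, and $\psi$ is unramified.

\begin{lem}\label{rational}
The subspace $R'(G)$ maps to zero in the complexified Grothendieck group of perfect complexes in $\Smb$.
\end{lem}

\begin{proof}
The torus of unramified characters of $L$ is generated by those of the maximal Levi subgroups containing $L$. By induction in stages we may assume that $P$ is maximal, so this torus is $\mathbb G_m$. The spaces $i_P(\pi\otimes\psi)^K$ form a vector bundle $V$ on $\mathbb G_m$ with an action of $\phi^*\bA$, where $\phi:\mathbb G_m\to X$ is the infinitesimal character. The map $\phi$ extends to a finite map $\mathbb P^1\to\bX$, which sends $0$ and $\infty$ to the strata of $P$ and of the opposite parabolic.

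Extend $V$ to a vector bundle on $\mathbb P^1$, and let $\overline V$ be the coherent sheaf it generates under $\phi^*\bA$ inside the rational sections of $V$. For each $\psi\in\mathbb G_m$ we get an exact sequence of $\bA$-modules
$$0\to\phi_*(\overline V(-1))\to\phi_*\overline V\to i_P(\pi\otimes\psi)^K\to0.$$
The first two terms do not depend on $\psi$. They are perfect, since $\bA$ has finite homological dimension along $\phi(\mathbb P^1)$.
\end{proof}

The following fact is essentially contained in the work of Dat \cite{Da} and Ciubotaru--He \cite{CH}. We deduce it from \cite[Theorem A]{CH}, which says that an element of the cocenter with vanishing constant terms in the cocenters of all proper Levi subgroups is represented by a function supported on elements compact modulo the center.

\begin{lem}\label{rigid}
If $\rho\in R(G)$ and $\chi_\rho$ vanishes on $G^c$, then $\rho\in R'(G)$.
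\end{lem}

\begin{proof}
We first show that if $h\in\cH$ is supported on noncompact elements and its trace vanishes on $R'(G)$, then $h=0$ in $\cH_G$. For this claim we allow any center and use induction on the semisimple rank. The constant terms of $h$ have the same two properties, so they vanish in the cocenters of proper Levi subgroups. Thus $h$ is represented by a function supported on elements compact modulo the center. Its traces are invariant under unramified twists of $G$, so by the density theorem $h=1_{G^0}h$ in $\cH_G$. An element of $G^0$ which is compact modulo the center is compact. Hence $h=1_{G^c}h=0$ in $\cH_G$.

Now suppose that $\rho\notin R'(G)$. There is a linear form on $R(G)/R'(G)$, supported on one Bernstein component, which is nonzero on $\rho$. By the trace Paley--Wiener theorem it is the trace of some $h\in\cH$. The trace of $1_{G^c}h$ also vanishes on $R'(G)$, because its constant terms are supported on compact elements. The claim applied to $h-1_{G^c}h$ gives $\chi_\rho(1_{G^c}h)=\chi_\rho(h)\ne0$.
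\end{proof}

\section{Hochschild homology and character values}\label{secHH}

For a component $X$ let $\cF$ be the sheafified Hochschild complex of $\bA$. It is a complex of $\mathcal O_{\bX}$-modules, bounded above, with coherent cohomology. Its restriction to $X$ is $A\Lot_{A^e}A$, where $A^e=A\otimes A^{op}$. As in \cite[\S4 and Lemma 5.2]{BK},
$$HH_0(\Smb)=\bigoplus_XH^0(\bX,\cF),\qquad HH^c_0(Sm)=\bigoplus_XH^0_c(X,\cF),$$
with compact supports in the sense of \cite{De}. The space $H^0(\bX,\cF)$ is the zeroth Hochschild homology of the category of perfect complexes of $\bA$-modules (see \cite{Ke}, \cite[\S4]{BK}). The Chern character $\chb(\rho)$ of a representation of finite length is the image of its Chern character with support $ch^c(\rho)\in HH_0^c(Sm)$.

\begin{theorem}\label{thmHH}
There is a unique isomorphism
$$\kappa:Im\bigl(HH_0^c(Sm)\to HH_0(\Smb)\bigr)\longrightarrow\KK^c_G$$
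such that $\tau(\kappa(\chb(\rho)))=1_{G^c}\chi_\rho$ for every representation $\rho$ of finite length.
\end{theorem}

By \cite[Lemma 2.8]{BK}, $WO_g(f)$ is the value of $\hat f$ at $g$. So the last equality gives \eqref{intro3}, and we obtain both parts of \cite[Conjecture 4.3]{BK}. To prove the Theorem we determine the kernel and the image of $\chb$.

\subsection{The kernel of the Chern character}

\begin{prop}\label{kernel}
For $\rho\in R(G)$ we have $\chb(\rho)=0$ if and only if $\chi_\rho$ vanishes on $G^c$.
\end{prop}

\begin{proof}
If $\chi_\rho$ vanishes on $G^c$, then $\chb(\rho)=0$ by Lemmas \ref{rigid} and \ref{rational}.

For the converse we may assume that $\rho$ belongs to one component $X$. Let $\pi$ be an irreducible representation of a compact open subgroup $K'$. On the block of $X$, the functor $Hom_{K'}(\pi,-)$ is the tensor product with a finitely generated projective right $A$-module $\Pi$. Extend $\Pi$ to a coherent right $\bA$-module $\overline\Pi$. Since $\bX$ is projective, the functor $R\Gamma(\bX,\overline\Pi\Lot_{\bA}-)$ sends perfect complexes to complexes with finite dimensional total cohomology. It therefore induces a functional on $H^0(\bX,\cF)$, whose value on $\chb(\rho)$ is the multiplicity of $\pi$ in $\rho$.

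If $\chb(\rho)=0$, all these multiplicities vanish. So $\chi_\rho$ vanishes on every compact open subgroup, and these subgroups cover $G^c$.
\end{proof}

\subsection{The image of the Chern character}

\begin{prop}\label{image}
The image of $HH_0^c(Sm)$ in $HH_0(\Smb)$ is spanned by the classes $\chb(\rho)$ of the irreducible representations.
\end{prop}

\begin{proof}
Fix $X$, and let $D_{\bX}$, $D_X$ be the dualizing complexes. All $Hom$ groups below are taken in derived categories. By Serre duality a functional on $H^0(\bX,\cF)$ is given by a morphism $\bar\lambda:\cF\to D_{\bX}$. Its composition with $H^0_c(X,\cF)\to H^0(\bX,\cF)$ depends only on the restriction $\lambda$ of $\bar\lambda$ to $X$. So we must show that $\lambda=0$ if the functional kills all $\chb(\rho)$.

Let $D_A=RHom_Z(A,D_X)$. For any complex of bimodules $V$ we have
\begin{equation}\label{adj}
Hom_Z(A\Lot_{A^e}V,D_X)=Hom_{A^e}(V,D_A).
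\end{equation}
In particular we may view $\lambda$ as a morphism of bimodules $A\to D_A$.

Since $A$ is finite over $Z$, the complex $D_A$ is its rigid dualizing complex \cite[\S5]{Ye}. The algebra $A^e$ describes a Bernstein block of $G\times G$. So it is Noetherian of finite homological dimension, and $A$ is a perfect bimodule. By \cite[Proposition 8.4]{VdB} (see also \cite[\S5]{Ye}), $D_A$ is inverse to $RHom_{A^e}(A,A^e)$ under the tensor product over $A$. This gives an isomorphism, natural in the bimodule $V$,
\begin{equation}\label{vdb}
Hom_{A^e}(A,D_A\Lot_AV)\cong HH_0(A,V).
\end{equation}
For $V=A$ it sends $\lambda$ to some $h\in A/[A,A]$.

Let $\rho$ be a simple $A$-module. Put $\rho^\vee=RHom_A(\rho,A)$, and let $ev:\rho\otimes\rho^\vee\to A$ be the evaluation map. The complex $A\Lot_{A^e}(\rho\otimes\rho^\vee)=RHom_A(\rho,\rho)$ has finite dimensional cohomology, and its $H^0$ is spanned by $Id_\rho$. The class $ch^c(\rho)$ is the image of $Id_\rho$ under the map induced by $ev$. By Serre duality for this complex and \eqref{adj}, our functional kills $\chb(\rho)$ exactly when $\lambda\circ ev=0$.

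For any complex of bimodules $V$ there are natural isomorphisms
$$Hom_{A^e}(\rho\otimes\rho^\vee,V)=Hom_A(\rho,V\Lot_A\rho)=Hom_{A^e}(A,V\Lot_AEnd_\Ce(\rho)).$$
For $V=A$ they send $ev$ to the action map $A\to End_\Ce(\rho)$. Hence for $V=D_A$ they send $\lambda\circ ev$ to the composition
$$A\xrightarrow{\ \lambda\ }D_A\to D_A\Lot_AEnd_\Ce(\rho).$$
By naturality of \eqref{vdb}, this composition vanishes if and only if $h$ maps to zero in $HH_0(A,End_\Ce(\rho))=\Ce$. That is, it vanishes if and only if $Tr(h,\rho)=0$.

If this holds for all $\rho$, then $h=0$ by the density theorem. Thus $\lambda=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmHH}}
By Proposition \ref{image}, the map $\chb$ sends $R(G)$ onto $Im(HH_0^c(Sm)\to HH_0(\Smb))$. By Theorem \ref{thmK}, the map $\rho\mapsto\tau^{-1}(1_{G^c}\chi_\rho)$ sends $R(G)$ onto $\KK^c_G$. By Proposition \ref{kernel} the two maps have the same kernel. This gives both the existence and the uniqueness of $\kappa$. \qed

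\end{document}
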